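\documentclass[11pt,a4paper]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\hf}{\tfrac12}
\newcommand{\Q}{\boldsymbol{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{\textbf{Virasoro characters from critical SOS models\\ with reflecting ends}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Critical restricted \textsc{sos} models are expected to be described by the unitary minimal models of conformal field theory. We prove this for the spectrum of the lattice with reflecting ends. For every unitary minimal model and every entry of its Kac table, the rescaled low-lying spectrum of a double-row transfer matrix converges, with multiplicities, to that of $L_0-c/24$ in the corresponding irreducible Virasoro module. The partition function converges to the character of this module. No hypothesis is made about Bethe roots or zeroes of eigenvalues. The proof rests on an exact sum rule at finite size, which equates a functional of each eigenvalue with the corner-transfer-matrix energy of a path.
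\end{abstract}

\begin{center}
\small Keywords: \textsc{sos} models, functional equations, open boundaries, conformal spectra
\end{center}

\tableofcontents

\section{Introduction}

Andrews, Baxter and Forrester \cite{ABF} showed that the heights of the elliptic solid-on-solid (\textsc{sos}) model can be restricted to $\{1,\dots,r-1\}$ without losing integrability. Huse \cite{Huse} recognized their exponents as those of the unitary minimal conformal field theories \cite{FQS}, which have central charge and conformal weights
\begin{equation}\label{kac}
c=1-\frac{6}{r(r-1)}\,,\qquad h_{\rho,s}=\frac{(r\rho-(r-1)s)^2-1}{4r(r-1)}\,.
\end{equation}
These models have since been the standard lattice realization of the minimal series. At criticality they are built from the Temperley--Lieb algebra, and so share their spectra with the Ising and three-state Potts chains \cite{PS} and the Fibonacci anyon chain \cite{Fei}.

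Integrability survives at a reflecting end \cite{Skl,BPO}. With domain walls on the other three sides the partition function is a determinant \cite{Fil}. Lamers \cite{Lam} characterized it by a functional equation coming from the dynamical reflection algebra, and asked about the homogeneous and thermodynamic limits; see \cite{RK,Hie} for related work. We study these limits for the same bulk weights and the same reflecting end, in the critical restricted regime. Long domain walls are incompatible with restricted heights, so we close the lattice with a second reflecting end.

In this geometry conformal invariance makes a sharp prediction, due to Cardy \cite{Car} and to Saleur and Bauer \cite{SB}; see \cite{BP} for its form with integrable boundary weights. After the bulk and surface free energies are removed, the partition function should converge to a \emph{single irreducible Virasoro character}.

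For $r=4$ this can be checked with free fermions \cite{OPW1,ZW}. For $r\ge5$ there are derivations from the Bethe ansatz and from functional equations \cite{BR,KP,OPW2,FP}. They assume a pattern for the Bethe roots or for the zeroes of the eigenvalues, and they also assume that every allowed pattern occurs exactly once. Rigorous results are available for zero-free solutions of such functional equations \cite{HR}, and for the finite-size energies of certain families of real Bethe states of the \textsc{xxz} chain \cite{Koz}. These do not identify the whole low-lying spectrum. To our knowledge the prediction has not been proved for any $r\ge5$.

We prove it for all $r$ and all entries of the Kac table, without classifying the zeroes. When the inhomogeneities of the lattice are pulled infinitely far apart, the eigenvectors become height paths. On the way, the phases of each eigenvalue wind by a total amount that equals the energy of the path in the configuration sums of \cite{ABF}. A residue computation shows that the same winding is a bilinear functional of the fused eigenvalues of the homogeneous model. Potential theory then shows that this functional measures the conformal energy. This explains, state by state, why off-critical configuration sums and critical partition functions are given by the same characters \cite{DJKMO,SB,Foda}.

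Several ingredients have precedents. Labelling eigenvectors through widely separated inhomogeneities, and deducing transversality from reality, are ideas from the study of the Bethe ansatz \cite{MTV,CLV}. The residue computation is a differential version of the dilogarithm argument of \cite{KP}, in the algebraic form emphasized in \cite{FS}. A correspondence between paths and patterns of zeroes was proposed in \cite{FP}.

\paragraph{Outline.} Section~\ref{sec:setup} defines the model and recalls the known results that we use. Section~\ref{sec:results} opens with our two theorems. Sections \ref{sec:fe}--\ref{sec:sum} establish the sum rule at finite size, and Sections \ref{sec:est}--\ref{sec:lim} take the limit. Section~\ref{sec:conc} lists what remains open. Three appendices contain the proofs of auxiliary lemmas.

\section{Set-up}\label{sec:setup}

Fix an integer $r\ge4$ and put $\gamma=\pi/r$. We write
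\[
[u]=\frac{\sin\gamma u}{\sin\gamma}\,,\qquad [u\pm x]=[u+x][u-x]\,,\qquad f^\pm(u)=f(u\pm\hf)\,.
\]

\subsection{Bulk: face operators}

A \emph{path} is a sequence of heights $a_i\in\{1,\dots,r-1\}$ with $|a_{i+1}-a_i|=1$. Paths of a given length form an orthonormal basis of the space of states. The Temperley--Lieb generator $e_i$ changes only $a_i$, and determines the face operator:
\begin{equation}
\langle a'|e_i|a\rangle=\delta_{a_{i-1},a_{i+1}}\frac{\sqrt{[a_i][a_i']}}{[a_{i-1}]}\,,\qquad R_i(u)=[1-u]+[u]\,e_i\,.
\end{equation}
Since $e_i/[2]$ is an orthogonal projector, $R_i(u)$ acts as $[1-u]$ on the kernel of $e_i$ and as $[1+u]$ on its image. It obeys the Yang--Baxter equation
\[
R_i(u)R_{i+1}(u+u')R_i(u')=R_{i+1}(u')R_i(u+u')R_{i+1}(u)\,.
\]

\subsection{Reflecting ends: double-row transfer matrix}

Fix $1\le\rho\le r-3$ and $1\le s\le r-1$. Let $\mathcal P_L$ be the set of paths $(a_0,\dots,a_L)$ with $a_0=\rho+1$ and $a_L=s$. We always take $L\equiv s-\rho-1 \bmod 2$. With a boundary parameter $\xi_0$ and inhomogeneities $\xi_1,\dots,\xi_L$, define
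\begin{align}
K(u)&=[\hf a_0-(a_1-a_0)u\pm\xi_0]\,,\\
\mathcal T_L(u)&=R_L(u-\xi_L)\cdots R_1(u-\xi_1)\,K(u)\,R_1(u+\xi_1)\cdots R_L(u+\xi_L)\,.
\end{align}
Up to gauge and normalization these are the trigonometric limits of the reflection matrix and the double-row monodromy matrix of \cite{Lam}. The transfer matrix acts on the span of $\mathcal P_L$ by
\begin{equation}
\langle a'|D(u)|a\rangle=\sum_{b=s\pm1}\frac{[b]}{[s]}\,\langle a',b|\mathcal T_L(u)|a,b\rangle\,.
\end{equation}
It is Hermitian for real $u$ and imaginary $\xi_l$. Write $D_L$ to show the length. Expanding the two factors $R_L$ gives
\begin{equation}\label{rec}
D_L(u)=[u\pm\xi_L]\,D_{L-1}(u)+[2-2u]\,\mathcal T_{L-1}(u)\,.
\end{equation}

\paragraph{Fusion.} Put $T(u)=D(u+\hf)$. Let $\sigma_m(u)=\prod_{i=1}^m[u+i-\frac{m+1}2\pm\xi_0]$, with $\sigma_m=1$ for $m\le0$. Define
\begin{gather}
W_{-1}=0\,,\qquad W_0(u)=[2u]\,\sigma_\rho(u)\prod_{l=1}^L[u\pm\xi_l]\,,\qquad W_1(u)=[2u]\,\sigma_{\rho-1}(u)\,T(u)\,,\notag\\
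W_0(u+\tfrac{j-1}2)\,W_{j+1}(u)=W_1(u+\tfrac j2)\,W_j(u-\hf)-W_0(u+\tfrac{j+1}2)\,W_{j-1}(u-1)\,.\label{fusion}
\end{gather}
We use the following standard facts, valid for all complex $\xi=(\xi_0,\dots,\xi_L)$ \cite{Skl,MN,BPO,Isa}.
\begin{itemize}
\item[(F1)] The $T(u)$ commute. They are polynomials in $y=\cos2\gamma u$, and $T(u)/[u]^{2L+2}\to2\cos\gamma s$ as $u\to\I\infty$.
\item[(F2)] The fusion hierarchy \eqref{fusion} closes: $W_{r-1}=0$.
\end{itemize}
Up to a scalar, $W_j$ is the transfer matrix whose auxiliary line carries the Jones--Wenzl projector on $j$ strands, and this projector vanishes for $j=r-1$. Fusion is performed column by column, so the inhomogeneities enter only through $W_0$. Finally, $R_i(x)R_i(-x)=[1\pm x]$ gives
\begin{equation}\label{special}
T(\pm\hf)=[2]\,[\tfrac{\rho+1}2\pm\xi_0]\prod_{l=1}^L[1\pm\xi_l]\,.
\end{equation}

\paragraph{Homogeneous model.} At $\xi=0$, $\tr D(u)^N$ is the partition function of a lattice with $2N$ rows, $L$ columns and two reflecting ends, periodic in the vertical direction. The associated Hamiltonian is
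\begin{equation}\label{ham}
H=-\sum_{i=1}^{L-1}e_i+\sin\gamma\,\cot\frac{\gamma a_0}2\,(a_1-a_0)=\frac1{[2]}-L\cos\gamma-\frac{\sin\gamma}{2\gamma}(\log D)'(0)\,.
\end{equation}
The bulk and surface free energies will be contained in $\Lambda_L=\kappa_0\,\kappa_\rho^2\,\kappa_1^{2L}$, where, for $m\ge1$,
\begin{align*}
\log\kappa_m(u)&=\log[\tfrac{m+1}2]+\int_{\mathbb R}\frac{\cosh((r-m-1)t)\,\sinh(ut)\,\sinh((1-u)t)}{t\,\sinh(rt)\,\cosh t}\,\D t\,,\\
\log\kappa_0(u)&=\log[2]-2\int_{\mathbb R}\frac{\sinh((r-3)t)\,\sinh t\,\sinh(2ut)\,\sinh(2(1-u)t)}{t\,\sinh(rt)\,\cosh(2t)}\,\D t\,.
\end{align*}

\subsection{Characters and configuration sums}

The irreducible Virasoro module with data \eqref{kac} has character
\[
\chi_{\rho,s}(q)=\frac{q^{-c/24}}{\prod_{n\ge1}(1-q^n)}\sum_{k\in\mathbb Z}\big(q^{h_{\rho+2k(r-1),s}}-q^{h_{\rho+2k(r-1),-s}}\big)\,.
\]
Since $h_{\rho,s}=h_{r-1-\rho,r-s}$, our labels cover the whole Kac table. For $a\in\mathcal P_L$ set $a_{-1}=\rho$ and
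\begin{equation}
\begin{gathered}
\mathcal E(a)=\frac14\sum_{l=0}^{L-1}(L-l)\,|a_{l+1}-a_{l-1}|\,,\qquad \epsilon_r(b)=\frac{b-1}4-\frac{b^2-1}{4r}\,,\\
\Delta(a)=\mathcal E(a)+\epsilon_r(s)-\epsilon_{r-1}(\rho)=h_{\rho,s}+\mathcal E(a)-\tfrac14(s-\rho)(s-\rho-1)\,.
\end{gathered}
\end{equation}
The evaluation of the configuration sums in \cite{ABF}, see also \cite{DJKMO}, states that
\begin{equation}\label{abf}
\sum_{a\in\mathcal P_L}q^{\Delta(a)-c/24}\ \nearrow\ \chi_{\rho,s}(q)\qquad\text{coefficientwise as }L\to\infty\,.
\end{equation}

\section{Scaling limit}\label{sec:results}

We now state our results. Throughout, $C$ denotes a positive constant that depends only on $r$ and may change from line to line.

\begin{theorem}[Conformal spectrum]\label{thm:spec}
Let $\xi=0$. For each $L$ the eigenvalues of $D(u)$, counted with multiplicity, can be labelled as $D_a(u)$, $a\in\mathcal P_L$, so that the following holds for $0\le u\le1$.
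\begin{itemize}
\item[i)] As $L\to\infty$, uniformly in $u$ and in paths with $\Delta(a)$ below any fixed bound,
\[
\log\frac{D_a(u)}{\Lambda_L(u)}=-\frac{2\pi\sin\pi u}{L}\Big(\Delta(a)-\frac c{24}+o(1)\Big)\,.
\]
\item[ii)] For $L\ge C$ and all paths,
\[
\log\frac{|D_a(u)|}{\Lambda_L(u)}\le-\frac{\sin\pi u}L\Big(\frac{\Delta(a)}C-C\Big)\,.
\]
\end{itemize}
\end{theorem}

Part (ii) ensures that no other states enter the low-lying spectrum.

\begin{theorem}[Virasoro characters]\label{thm:char}
Let $\xi=0$ and $0<u<1$. As $L,N\to\infty$ with $N/L\to\delta\in(0,\infty)$,
\[
\Lambda_L(u)^{-N}\,\tr D(u)^N\longrightarrow\chi_{\rho,s}\big(\E^{-2\pi\delta\sin\pi u}\big)\,.
\]
Let $v=\pi\sin\gamma/\gamma$, and let $E_L$ be the affine function of $L$ obtained by replacing $D$ with $\Lambda_L$ in \eqref{ham}. For each $n$, the $n$th lowest eigenvalue of $L(H-E_L)/\pi v$ converges to that of $L_0-c/24$ in the irreducible module of weight $h_{\rho,s}$. Moreover $\tr q^{L(H-E_L)/\pi v}\to\chi_{\rho,s}(q)$ for $0<q<1$.
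\end{theorem}

\begin{remark}
For $\rho=1$ we have $H=\cos\gamma-\sum_{i=0}^{L-1}e_i$, acting on all paths from $a_{-1}=1$ to $a_L=s$. These spaces are the irreducible modules of the Temperley--Lieb algebra modulo the Jones--Wenzl projector. Theorem~\ref{thm:char} therefore gives the scaling limit of the uniform open chain $-\sum e_i$ in any representation of this quotient. For $r=5$ this is the open Fibonacci chain, with $c=7/10$. For $r=6$ it includes the critical three-state Potts chain with free ends, whose limit is $\chi_{1,1}+2\chi_{1,3}+\chi_{1,5}$.
\end{remark}

\subsection{Functional equations}\label{sec:fe}

From now on $T$ and $W_j$ denote eigenvalues. Let $\mathcal C$ be the chamber of imaginary $\xi$ with $0<\Im\xi_0<\dots<\Im\xi_L$. Consider Baxter's equation
\begin{equation}\label{bax}
W_1(u)F(u)=W_0(u+\hf)F(u-1)+W_0(u-\hf)F(u+1)\,.
\end{equation}
Its solutions in $\mathbb C[y]$ form a module $S$ over $\mathbb C[\tau]$, where $\tau=\cos2\pi u$ has degree $r$ in $y$.

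\begin{lemma}[Polynomial solutions]\label{lem:PQ}
For $\xi$ in a complex neighbourhood of $\mathcal C$, the module $S$ has a basis $\Q=(P,Q)$ such that
\begin{equation}\label{det}
W_j(u)=\det\big(\Q(u+\tfrac{j+1}2),\,\Q(u-\tfrac{j+1}2)\big)\,.
\end{equation}
The degrees of $P$ and $Q$ add up to $L+\rho+1$, and are congruent to $\hf(L+\rho+1\pm s)$ modulo $r$. The vectors $\Q(\xi_0-\frac\rho2+i)$, $0\le i\le\rho$, span a line.
\end{lemma}

The proof is in Appendix~\ref{app:PQ}; compare \cite{BGJN} for generic $\gamma$. From \eqref{det} and the Pl\"ucker relation we get
\begin{gather}
W_j^+W_j^-=W_{j-1}W_{j+1}+W_0(u+\tfrac{j+1}2)\,W_0(u-\tfrac{j+1}2)\,,\label{hirota}\\
W_{r-2-j}(u)=-W_j(u+\tfrac r2)\,,\qquad W_j(\hf)=W_0(\tfrac{j+1}2)\,.\label{half}
\end{gather}
Also $T_j=W_j/([2u]\sigma_{\rho-j})$ is a polynomial in $y$ of degree at most $L+\min(j,\rho)$. By continuity these consequences hold on the closure $\bar{\mathcal C}$, where the $T_j$ have real coefficients.

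\paragraph{Normalization.} By \emph{the strip} we mean $|\Re u|\le\hf$. Given an even function $\Pi$ that is positive on the imaginary axis, its \emph{outer function} is the zero-free function $N$ on the strip, positive for real $u$, such that $\log|N|$ is the Poisson integral of the boundary values $\hf\log\Pi(\I t)$ at $\pm\hf+\I t$. It is even, and satisfies $N^+N^-=\Pi$, which continues it beyond the strip.

For $1\le j\le r-3$ let $N_j$ be the outer function of
\[
\Pi_j(u)=\frac{W_0(u+\frac{j+1}2)\,W_0(u-\frac{j+1}2)}{[2u\pm1]\,\sigma^+_{\rho-j}(u)\,\sigma^-_{\rho-j}(u)}\,.
\]
After cancellation, $\Pi_j$ is $[2u\pm(j+1)]/[2u\pm1]$ times factors $[m\pm(u+\xi_l)][m\pm(u-\xi_l)]$ with $1\le m\le r-2$. It has no zeroes in the strip, so $1/N_j$ is analytic for $|\Re u|\le1$. Fourier transformation gives
\[
N_1(u-\hf)=\kappa_0(u)\,\kappa_\rho(u+\xi_0)\,\kappa_\rho(u-\xi_0)\prod_{l=1}^L\kappa_1(u+\xi_l)\,\kappa_1(u-\xi_l)\,.
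\]
Put $t_j=T_j/N_j$ and $t_0=t_{r-2}=1$. At $\xi=0$ we then have $D(u)=\Lambda_L(u)\,t_1(u-\hf)$. Finally let
\[
\psi_x(u)=\tan\tfrac\pi2(u+x)\,\tan\tfrac\pi2(u-x)\,,\qquad \phi(u)=\tan^2\tfrac{\pi u}2\,,\qquad \Phi_j=\phi\ \psi_{\xi_0}^{\delta_{j,\rho}}\prod_{l=1}^L\psi_{\xi_l}^{\delta_{j,1}}\,.
\]
Note that $\Phi_j^+\Phi_j^-=1$.

\begin{lemma}[$T$-system]\label{lem:T}
For $\xi\in\bar{\mathcal C}$ and $1\le j\le r-3$, the function $t_j$ is even, real on both axes and analytic for $|\Re u|\le1$. It satisfies
\begin{equation}\label{T}
t_j^+t_j^-=1-\Phi_j\,t_{j-1}\,t_{j+1}\,,\qquad t_j(\hf)=1\,,
\end{equation}
and $|t_j|\le[j+1]$ on the strip.
\end{lemma}

\begin{proof}
The value at $\hf$ follows from \eqref{half}. Dividing \eqref{hirota} by its last term gives \eqref{T} with some coefficient $\Phi_j$ that does not depend on the eigenvalue. This coefficient is bounded and analytic in the strip, with the stated zeroes. It has modulus one on the boundary, because $|W_j(u)/t_j(u)|=|W_0(u+\frac j2)|$ on $\Re u=\hf$ for $0\le j\le r-2$. It equals $1$ at $u=\hf$ by \eqref{half}. These properties determine it.

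The $t_j$ are bounded on the strip, by the bound on their degrees. Let $m=\max_j\sup|t_j|/[j+1]$, and suppose that $m>1$. On the boundary, \eqref{T} reads $|t_j(\hf+\I t)|^2=1-(\Phi_jt_{j-1}t_{j+1})(\I t)$. For a maximizing $j$ the maximum principle gives
\[
m^2[j+1]^2\le1+m^2[j][j+2]=1+m^2([j+1]^2-1)\,,
\]
which is a contradiction.
\end{proof}

\subsection{Labelling by paths}

\begin{lemma}[No crossing]\label{lem:cross}
Let $\Sigma$ be the analytic set of pairs $(\xi,T)$ such that $T$ is an eigenvalue at $\xi$. Near any point over $\mathcal C$, $\Sigma$ is the graph of a holomorphic function of $\xi$.
\end{lemma}

This is proved in Appendix~\ref{app:cross}. As $\mathcal C$ is convex, the eigenvalues form disjoint analytic \emph{branches} over it. Each branch extends continuously to $\bar{\mathcal C}$, since its cluster set at a boundary point is connected and finite.

By \eqref{T}, the numbers $t_\rho(\xi_0-\hf)$ and $t_1(\xi_l-\hf)$, $l\ge1$, have modulus one. On a given branch let $\theta_0$ and $\theta_l$ be their continuous arguments, normalized to vanish at $\xi=0$. The faces of $\bar{\mathcal C}$ are connected and contain $\xi=0$. Hence
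\begin{equation}\label{walls}
\theta_0=0\ \text{ if }\xi_0=0\,,\qquad\theta_1=0\ \text{ if }\xi_1=0\,,\qquad\theta_{l+1}=\theta_l\ \text{ if }\xi_{l+1}=\xi_l\quad(l\ge1)\,.
\end{equation}
We compactify the face $\xi_0=0$ to the cube of gaps $g_l=\Im(\xi_l-\xi_{l-1})\in[0,\infty]$, $1\le l\le L$. We write $\infty$ for the corner where all gaps are infinite.

\begin{proposition}[Winding]\label{prop:wind}
The branches have multiplicity one and are in bijection with $\mathcal P_L$. On the branch labelled by $a$,
\begin{equation}\label{theta}
\theta_l(\infty)=-2\pi\Big(\epsilon_r(a_l)-\epsilon_r(a_{l-1})+\frac14\sum_{m=0}^{l-1}|a_{m+1}-a_{m-1}|\Big)\,,\qquad1\le l\le L\,.
\end{equation}
\end{proposition}

\begin{proof}
Formula \eqref{theta} says that $\theta_1(\infty)=\hf(\gamma-\pi)+(a_1-a_0)(\gamma a_0-\pi)$ and
\begin{equation}\label{incr}
\theta_{l+1}(\infty)-\theta_l(\infty)=\begin{cases}\gamma-\pi&\text{if }a_{l-1}\ne a_{l+1}\,,\\-\gamma\pm(\pi-2\gamma b)&\text{if }(a_{l-1},a_l,a_{l+1})=(b,b\pm1,b)\,.\end{cases}
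\end{equation}

Put $\hat R_i(u)=R_i(u)/\kappa_1(u)$ and $\hat K(u)=[2-2u]K(u)/\big(\kappa_0(u)\kappa_1(2u)\kappa_\rho(u)^2\big)$. These are unitary for imaginary $u$. Move $\xi_l$ to the last column with the Yang--Baxter equation, and apply \eqref{rec} at $u=\xi_l$. This shows that $\E^{\I\theta_l}$ is the eigenvalue of
\begin{align*}
Y_l={}&\hat R_{l-1}(\xi_l-\xi_{l-1})\cdots\hat R_1(\xi_l-\xi_1)\,\hat K(\xi_l)\,\hat R_1(\xi_l+\xi_1)\cdots\hat R_{l-1}(\xi_l+\xi_{l-1})\\
&\times\hat R_l(\xi_l+\xi_{l+1})\cdots\hat R_{L-1}(\xi_l+\xi_L)\,\hat R_{L-1}(\xi_l-\xi_L)\cdots\hat R_l(\xi_l-\xi_{l+1})\,.
\end{align*}
As $u$ goes from $0$ to $\I\infty$, the argument of $[m+u]$ changes by $\frac\pi2-\gamma m$ for $0<m<r$. That of $\kappa_m$ changes by $\gamma/2$ for $m\ge1$, because $\kappa_m$ is positive on $\Re u=\hf$ and grows like $\E^{-\I\gamma u}$. The total change for $\kappa_0$ is zero. Thus the $Y_l$, and with them the $\theta_l$, are continuous on the cube.

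On the edge where only $g_1$ is finite, $Y_1=\hat K(\xi_1)$ is diagonal, with two entries that differ for $\xi_1\ne0$. Adding up the changes of argument and using \eqref{walls} gives the stated value of $\theta_1(\infty)$.

At the corner, $Y_{l+1}=B_lY_lB_l$ with $B_l=\hat R_l(\I\infty)=-\I\,\E^{\I\gamma/2}(1-\E^{-\I\gamma}e_l)$. We show by induction that $Y_l(\infty)$ is diagonal, with phases \eqref{theta} modulo $2\pi$. Consider a block in which only $a_l$ varies. If it is one-dimensional, the eigenvalue of $B_l^2$ gives \eqref{incr} modulo $2\pi$. If it is two-dimensional, with $a_{l-1}=a_{l+1}=b$, then $Y_l\propto\operatorname{diag}(\E^{\I\gamma b},\E^{-\I\gamma b})$. The identity
\[
\E^{\I\gamma b}[b+1]+\E^{-\I\gamma b}[b-1]=\E^{\I\gamma}[2b]
\]
shows that $Z=Y_l(\infty)B_l$ is traceless. So $Y_lY_{l+1}=Z^2=-\E^{-\I\gamma}\det Y_l$, which again gives \eqref{incr} modulo $2\pi$.

As $\E^{2\I\gamma b}\ne1$, the eigenvalue of $Y_l(\infty)$ and either of $a_{l-1},a_l$ determine the other. The joint spectrum at the corner is therefore simple. This proves the first assertion.

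It remains to fix the multiples of $2\pi$. On the edge where only $x=\xi_{l+1}-\xi_l$ is finite,
\[
Y_l=Z\hat R_l(-x)\,,\qquad Y_{l+1}=\hat R_l(x)Z\,,
\]
and the other $Y_m$ are constant. The branch thus stays in one block, and $\theta_l+\theta_{l+1}$ is constant. By \eqref{walls}, the left-hand side of \eqref{incr} is twice the change of $\theta_{l+1}$ along the edge. In a one-dimensional block this is $\gamma-\pi$ on the kernel of $e_l$ and $\pi-3\gamma$ on its image, as claimed.

In a two-dimensional block, $Z$ is a constant multiple of a traceless Hermitian involution $\varsigma$. Also $\hat R_l(x)=\E^{-\I\arg\kappa_1(x)}\E^{\I\alpha\varsigma'}$, where $\varsigma'=2e_l/[2]-1$ and $\alpha=\arg[1+x]\in[0,\frac\pi2-\gamma]$. The eigenvalues of $\E^{\I\alpha\varsigma'}\varsigma$ are $\pm\E^{\pm\I\beta}$, with $\sin\beta=\hf\tr(\varsigma\varsigma')\sin\alpha$. Hence $|\beta|<\pi/2$ along the whole edge, and $\theta_{l+1}(\infty)-\theta_l(\infty)+\gamma\in(-\pi,\pi)$. This forces \eqref{incr}.
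\end{proof}

We define $D_a$ as the value at $\xi=0$ of the branch labelled by $a$.

\subsection{An exact sum rule}\label{sec:sum}

Let $f,g$ be even, real and analytic near $[-\hf,\hf]$, with $f(\hf)=g(\hf)=1$. Suppose that $f(u-\hf)$ and $g(u)$ have no common zero in $[0,\hf]$. Define
\begin{equation}
\pair fg=-\int_0^{1/2}\log|f(u-\hf)|\ \D\log|g(u)|\,,
\end{equation}
with a principal value at interior zeroes of $g$. Equivalently, one integrates by parts near the zeroes of $g$, so that the derivative always falls on a non-vanishing function. The pairing is therefore symmetric, additive under products, and continuous under uniform convergence near $[-\hf,\hf]$. Set
\begin{equation}
\F=\sum_{j=1}^{r-3}\pair{\Phi_j}{t_j}+\sum_{j=1}^{r-4}\pair{t_j}{t_{j+1}}\,.
\end{equation}
Call two functions \emph{adjacent} if they are paired here, and let $n_f$ be the product of the functions adjacent to $f$. Then \eqref{T} reads $t_j^+t_j^-=1-n_{t_j}$. So $t_j(u)=0$ implies $n_{t_j}(u\pm\hf)=1$ at those of the two points that lie in the strip. Hence $\F$ is well defined, and continuous on each branch over $\bar{\mathcal C}$.

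\begin{lemma}[Conservation law]\label{lem:cons}
On each branch, $\F-\pi\sum_{l=0}^L\theta_l$ is constant.
\end{lemma}

\begin{proof}
By continuity it suffices to differentiate at generic $\xi\in\mathcal C$, where the degrees of the $T_j$ and the multiplicities of their zeroes in $u$ are locally constant. Let $\delta$ be a derivative along $\mathcal C$, and put
\begin{gather*}
\Omega(f,g)=\delta\log f\ \partial_u\log g-\delta\log g\ \partial_u\log f\,,\\
\omega(u)=\sum_{(f,g)}\Omega\big(f(u-\hf),g(u)\big)\,.
\end{gather*}
The sum runs over \emph{ordered} adjacent pairs. Integration by parts gives $2\,\delta\F=-\int_0^{1/2}\omega\,\D u$, as a principal value. There are no boundary terms, since all functions equal $1$ at $\pm\hf$.

By antisymmetry, $\omega(u+\hf)-\omega(u)=\sum_f\Omega(n_f,f^+f^-)$. Each term vanishes, because $f^+f^-$ is either $1$ or $1-n_f$. So $\omega$ has period $\hf$.

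Next we find its poles in $0\le\Re u<\hf$, $\Im u\ge0$. In each term at most one entry vanishes at a given point, and we group the singular terms by that entry. If $g=t_j$ vanishes at $u$, put $\tilde g(u)=g(u-1)$. The corresponding terms add up to
\[
\Omega(1-g\tilde g,\,g)=\frac{\delta g\ \partial_u\tilde g-\delta\tilde g\ \partial_ug}{1-g\tilde g}\,,
\]
which is regular. The same holds if $t_j$ vanishes at $u-\hf$. The zero of $\phi$ at $u=0$ gives no pole, since $\delta t_j(-\hf)=0$. The zero of $\psi_{\xi_l}$ at $u=\xi_l$ gives a pole with residue $(\delta+\delta\xi_l\,\partial_u)\log t_j(u-\hf)|_{u=\xi_l}=\I\,\delta\theta_l$.

Finally let $u\to\I\infty$. By (F1) and \eqref{fusion}, $t_j$ tends to $\pm\sin((j+1)\gamma s)/\sin\gamma s$. If this limit is non-zero, both logarithmic derivatives of $t_j$ tend to zero, as do those of $\Phi_j$. Otherwise they remain bounded. Two consecutive limits cannot both vanish, so $\omega\to0$. The residue theorem now gives $\int_0^{1/2}\omega\,\D u=-2\pi\sum_l\delta\theta_l$.
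\end{proof}

\begin{proposition}[Sum rule]\label{prop:sum}
Let $\F_r=-\pi^2(r-2)(r-3)/(12r)$. For every $L$, the eigenvalue $D_a$ of the homogeneous model satisfies
\begin{equation}\label{sumrule}
\F=\F_r+2\pi^2\big(\mathcal E(a)+\epsilon_r(s)\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
For $L=0$, where $s=\rho+1$, this is computed in Appendix~\ref{app:empty}. For general $L$ keep $\xi_0=0$ and let all gaps tend to infinity. By \eqref{rec}, $T(u)/\prod_{l\ge1}[u\pm\xi_l]$ converges locally uniformly to the eigenvalue for $L=0$. The $t_j$ and $\Phi_j$ then converge to their counterparts for $L=0$, and so does $\F$. By \eqref{theta},
\[
\sum_{l=1}^L\theta_l(\infty)=-2\pi\big(\mathcal E(a)+\epsilon_r(s)-\epsilon_r(\rho+1)\big)\,.
\]
Lemma~\ref{lem:cons} completes the proof.
\end{proof}

\subsection{Estimates for all eigenvalues}\label{sec:est}

From now on $\xi=0$ and $L\ge C$. Thus $\Phi_1$ contains the factor $\phi^L$, while the other $\Phi_j$ do not depend on $L$.

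Let $\mathcal B$ be the class of even real functions $b$, analytic on the strip, with $|b|\le1=b(\hf)$, that decay at most exponentially. Their Riesz representation can be written as
\begin{equation}
-\log|b(u)|=\int k(u,z)\,\D\mu_b(z)\,,\qquad k(u,z)=-\frac{\log|\psi_\zeta(u)\,\psi_{\bar\zeta}(u)|}{8\Re z}\,,\quad z=\E^{\I\pi\zeta}\,.
\end{equation}
Here $\mu_b$ is a positive measure on the half-disc $|z|\le1$, $\Re z\ge0$, and $k$ is extended to the diameter by continuity. A zero $\zeta$ of $b$ with $\Im\zeta\ge0$ contributes an atom of mass $4\Re z$, halved if $\zeta$ is real. The diameter carries the density $-\frac2\pi\log|b(\hf+\I t)|$ at $z=\pm\I\E^{-\pi t}$.

\begin{lemma}[Positivity]\label{lem:pos}
\leavevmode
\begin{itemize}
\item[i)] For $0\le u<\hf$, the ratio $k(u,z)/\cos\pi u$ is at least $1/C$. It is $1+O(|z|^2)$ as $z\to0$, and is at most $2/(1-|z|)^2$ on the diameter. Also $\int_t^{t+1}k(\I t',z)\,\D t'\le C\E^{\pi|t|}$.
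\item[ii)] For $b,b'\in\mathcal B$ whose pairing is defined,
\[
\pair\phi b=\pi\int\frac{\Re\arctan z}{\Re z}\,\D\mu_b(z)\,,\qquad 0\le\pair b{b'}\le\frac{\pair\phi b\,\pair\phi{b'}}{\pi^2}\,.
\]
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app:pos}. Let $\beta_j$ be the outer function of $(1-[j][j+2]\varepsilon_j\Phi_j)^{-1}$, where the sign $\varepsilon_j$ makes $\varepsilon_j\Phi_j\le0$ on the imaginary axis. By Lemma~\ref{lem:T}, both $\beta_j$ and $b_j=\beta_jt_j$ lie in $\mathcal B$. We measure the size of an eigenvalue by
\[
\nu=\text{total mass of }\mu_{b_1}\,,\qquad M=\min\big(\sqrt{1+L\nu},\,L\big)\,.
\]

At a zero $\zeta$ of $t_1$ with $\Re\zeta,\Im\zeta\ge0$, equation \eqref{T} gives $1/C\le|\phi(\zeta-\hf)|^L\le(1-\Im z)^L$. So the atoms of $\mu_{b_1}$ lie in $|\Im z|\le C/L$. The density of $\mu_{\beta_1}$ is at most $C(1-|z|)^{2L}$, and by \eqref{T} so is that of $\mu_{b_1}$ for $|z|\ge C/L$. Lemma~\ref{lem:pos} now gives
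\begin{gather}
\nu/C\le\pair\phi{b_1}\le C(\nu+1/L)\,,\qquad\pair\phi{\beta_1}\le C/L\,,\label{p1}\\
\log|t_1(u)|\le(C/L-\nu/C)\cos\pi u\qquad(-\hf\le u\le\hf)\,.\label{upper}
\end{gather}

The next lemma shows that $\nu$ controls all the $t_j$. Let $G(u+\frac r2)$ be the outer function of $[u+\frac r2]$. Then $G^+G^-=[u]$ and $G(r-u)=G(u)$, and $G$ is analytic and zero-free for $-\hf<\Re u<r+\hf$. Comparing moduli on the boundary of the strip gives
\begin{equation}\label{G}
G(\hf+u)\,G(\hf-u)=\frac{[u]}{\tan\frac{\pi u}2}\,,\qquad N_j=N_j|_{L=0}\ \big(G(\tfrac{j+1}2+u)\,G(\tfrac{j+1}2-u)\big)^{2L}\,.
\end{equation}
Put $\hat T(u)=T(u)/\big(G(u+1)G(u-1)\big)^{2L}$.

\begin{lemma}[Growth]\label{lem:growth}
For $\frac98\le\Re u\le r-\frac98$ we have $|\hat T(u)|\le\E^{CM+2\gamma|\Im u|}$. For all $j$ we have $|t_j|\le\E^{CM}$ on $|\Re u|\le\frac34$, and $\pair\phi{t_j}\le CM$.
\end{lemma}

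\begin{proof}
On the cylinder $\mathbb C/r\mathbb Z$ define
\[
V(u)=\log\Big|\frac{T(u)}{[u\pm1]}\Big|-2L\times\begin{cases}\log|G(1+u)\,G(1-u)|&|\Re u|\le1\,,\\ \log|G(u+1)\,G(u-1)|&1\le\Re u\le r-1\,.\end{cases}
\]
The two expressions agree on the lines $\Re u=\pm1$. Bounding $D(u)$ by the product of the norms of its factors gives $V\le CL$ away from $u=\pm1$. We may therefore assume that $\nu\le L$.

By \eqref{G}, $G(u-1)/G(1-u)=\tan\frac\pi2(u-\hf)$. So the normal derivative of $V$ jumps by $O(L\E^{-\pi|t|})$ at $\pm1+\I t$. Apart from these jumps and the poles at $\pm1$, $V$ is subharmonic. Equation \eqref{T} at $u=\hf+\I t$ gives $|t_1(1+\I t)\,t_1(\I t)|\le C$, whence
\[
V(\pm1+\I t)\le C+2\log^+(1/|t|)-\log|b_1(\I t)|\,.
\]

Consider $U(u)=\int_0^1\max(V(u+\I t),0)\,\D t$, which is bounded. For $\ell\ge2$ cut the cylinder along the two slits $\pm1+\I[-\ell,\ell]$. On the slits $U\le C(1+\nu\E^{\pi\ell})$, by Lemma~\ref{lem:pos}(i). Off the slits, the negative part of the Laplacian of $U$ lies on the two lines and has density at most $CL\E^{-\pi|t|}$.

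The Green function of the slit cylinder, integrated over a unit segment at distance $d$ beyond the tips, is $O(1+d)$. This is uniform in $\ell$, since shortening the slits to unit length at those tips only increases the Green function. The maximum principle gives
\[
U\le C\big(1+\nu\,\E^{\pi\ell}+L\,\E^{-\pi\ell}\big)\,.
\]
Choosing $\E^{\pi\ell}=CL/\sqrt{1+L\nu}$ yields $U\le CM$. The sub-mean-value inequality gives $V\le CM$ at distance at least $\frac18$ from the lines. This is the first claim.

The recursion \eqref{fusion} is unchanged if each $W_m(u)$ is divided by $\big(G(u+\frac{m+1}2)G(u-\frac{m+1}2)\big)^{2L}$, and then $W_0$ becomes independent of $L$. By \eqref{half} and \eqref{G}, $t_j(u)$ is therefore a polynomial in
\[
\hat T(u+\tfrac{j+3}2)\,,\ \hat T(u+\tfrac{j+5}2)\,,\ \dots\,,\ \hat T(u+r-\tfrac{j+3}2)
\]
with coefficients independent of $L$. For $|\Re u|\le\frac34$ the coefficients have poles only in $\hf\mathbb Z$. At $\pm\I\infty$ they compensate the factors $\E^{2\gamma|\Im u|}$, because the recursion involves only ratios of $W_1$ and $W_0$. As $t_j$ is analytic, the maximum principle gives the second claim.

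Since $t_j(\hf)=1$, the Poisson--Jensen formula now gives
\[
\log|t_j(\hf-x)|=\sum_\zeta\log\Big|1-\frac x{\frac12-\zeta}\Big|+O(Mx)\qquad(0\le x\le\hf)\,,
\]
where the sum runs over the $O(M)$ zeroes with $|\zeta|<\frac58$. Insert this in
\[
\pair\phi{t_j}=-2\pi\int_0^{1/2}\log|t_j(\hf-x)|\,\frac{\D x}{\sin\pi x}\,.
\]
Each zero contributes at most $C\int_0^2\big|\log|1-x|\big|\,\D x/x\le C$. This proves the last claim.
\end{proof}

\begin{proposition}[Comparison]\label{prop:comp}
Every eigenvalue $D_a$ satisfies $L\nu/C-C\le\Delta(a)\le C(1+L\nu)$.
\end{proposition}

\begin{proof}
By \eqref{sumrule} it suffices to prove this for $\F$. By \eqref{p1}, $\pair{\Phi_1}{t_1}$ lies between $L\nu/C-C$ and $C(1+L\nu)$. For $j\ge2$ the function $\beta_j$ is independent of $L$, so $\pair\phi{b_j}\le CM$ by Lemma~\ref{lem:growth}.

Expand the other terms of $\F$ using $t_j=b_j/\beta_j$, and apply Lemma~\ref{lem:pos}(ii). Every negative term contains some $\beta_j$, and these terms total at most $C(M+\nu)$ in size. The positive terms total at most $C(M^2+M\nu)\le C(1+L\nu)$. Since $M\le\sqrt{1+L\nu}$ and $L$ is large, the claim follows.
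\end{proof}

\subsection{Reduction and the limit}\label{sec:lim}

For low-lying eigenvalues the first equation of \eqref{T} decouples near the real axis, and the others become the system for $r-1$. Let primes refer to the model with $r'=r-1$, $\rho'=\rho-1$ and $L=0$. Appendix~\ref{app:empty} describes it, including the case $\rho'=0$.

\begin{proposition}[Reduction]\label{prop:red}
Let $L\to\infty$ along eigenvalues with $L\nu$ bounded. Then $t_1\to1$ and $t_{j+1}\to t_j'$, locally uniformly for $|\Re u|<\frac34$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:growth} we may pass to a subsequence along which $\hat T$ converges and $t_{j+1}\to\tilde t_j$. As $\nu\to0$, we have $\tilde t_0=1$. For $r=4$ nothing more is needed, so let $r\ge5$.

The $\tilde t_j$ satisfy the primed system \eqref{T}, which continues them meromorphically to $\mathbb C$. It suffices to show that $\tilde t_1=t_1'$. Put $\tilde W_j=W_j'\,\tilde t_j/t_j'$ for $0\le j\le r'-2$. These functions obey the primed relation \eqref{hirota}. Hence they are given by \eqref{det}, for a fundamental solution $\tilde\Q$ of \eqref{bax} with coefficients $\tilde W_0,\tilde W_1$.

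We have $\tilde W_{r'-2}(u)=-\tilde W_0(u+\frac{r'}2)$. So \eqref{hirota} at $j=r'-2$ gives $\tilde W_{r'-1}=0$, which means that $\tilde\Q(u+r')$ is proportional to $\tilde\Q(u)$. The value of $\tilde W_{r'-2}$ shows that the factor is $1$. Thus $\tilde T=N_1'\tilde t_1$ is even and $r'$-periodic, and \eqref{half} holds for the $\tilde W_j$.

Let $A(u)=N_{r-3}(u)|_{L=0}/\sigma_{\rho-1}(u+\frac r2)$. This is the outer function of
\begin{equation}\label{A}
\frac{[2u\pm2]}{[2u\pm1]}\,[u\pm\tfrac{r-\rho-1}2]^2\,,
\end{equation}
where the last factor is absent if $\rho=0$. By \eqref{half} and \eqref{G},
\[
\hat T(u+\tfrac r2)=A(u)\,t_{r-3}(u)\,,\qquad\tilde T(u+\tfrac{r'}2)=A'(u)\,\tilde t_{r'-3}(u)=\frac{A'(u)}{A(u)}\,\lim\hat T(u+\tfrac r2)\,.
\]
Since $r'-\rho'=r-\rho$, the function \eqref{A} and its primed version have the same zeroes and poles for $|\Re u|<\frac{r-3}2$. Therefore $A'/A$ is analytic for $|\Re u|<\frac r2-1$.

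It follows that $\tilde T$ is analytic for $\frac58<\Re u<r'-\frac58$. It is also analytic for $|\Re u|<\frac34$, so it is entire. On both regions Lemma~\ref{lem:growth} gives $\tilde T=O(\E^{2\gamma'|\Im u|})$. Hence $\tilde T$ is a polynomial of degree at most one in $\cos2\gamma'u$. It agrees with $T'$ at $u=\hf$ and $u=\frac{r'+1}2$, because $\tilde t_j(\hf)=1$. So $\tilde T=T'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
Recall that $D_a(u)=\Lambda_L(u)\,t_1(u-\hf)$. Part (ii) follows from \eqref{upper} and Proposition~\ref{prop:comp}.

For (i), take any sequence of paths with $\Delta(a)$ bounded. By Proposition~\ref{prop:comp}, $L\nu$ is bounded. An atom of $\mu_{b_1}$ has mass at least $2\Re z$ and lies in $|\Im z|\le C/L$, so it lies within $O(1/L)$ of the origin. By the bounds on the densities and Lemma~\ref{lem:pos}(i), there are bounded numbers $\eta_L$ such that
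\[
-L\log t_1(u)=(\eta_L+o(1))\cos\pi u\qquad\text{uniformly on }[-\hf,\hf]\,.
\]
Consequently $L\pair\phi{t_1}=\pi\eta_L+o(1)$. By Proposition~\ref{prop:red}, continuity of the pairing and Appendix~\ref{app:empty},
\[
\F-L\pair\phi{t_1}\longrightarrow\F'=\F_{r-1}+2\pi^2\epsilon_{r-1}(\rho)\,.
\]
Now $\F_r-\F_{r-1}=-\pi^2c/12$. The sum rule \eqref{sumrule} therefore gives $\eta_L=2\pi(\Delta(a)-c/24)+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
Theorem~\ref{thm:spec}(i) and \eqref{abf} give convergence of the partition function term by term. Theorem~\ref{thm:spec}(ii) and \eqref{abf} give a summable bound. For the Hamiltonian, divide both parts of Theorem~\ref{thm:spec} by $u$, let $u\to0$, and use \eqref{ham}.
\end{proof}

\section{Conclusion}\label{sec:conc}

We have shown that the critical restricted \textsc{sos} models with reflecting ends have the spectra of the unitary minimal models (Theorem~\ref{thm:spec}), and that every character of these models is a limit of lattice partition functions (Theorem~\ref{thm:char}). The multiplicities come from the sum rule (Proposition~\ref{prop:sum}), which holds for every eigenvalue at every size.

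For each entry of the Kac table we treated one value of the boundary parameter, $\xi_0=0$. We have not treated periodic boundary conditions, where left- and right-moving excitations must be separated. Our results concern spectra, and do not prove the convergence of the lattice Virasoro generators proposed in \cite{KS}. The conservation law uses only the form of \eqref{T}, so it may also apply to fused models and to models of higher rank.

\appendix

\section{Properties of the eigenvalues}

\subsection{Polynomial solutions}\label{app:PQ}

\begin{proof}[Proof of Lemma~\ref{lem:PQ}]
On a generic orbit $u+\mathbb Z$, take a pair of solutions of \eqref{bax} whose Wronskian is $W_0$. Its determinants \eqref{det} obey \eqref{fusion}, so they equal the $W_j$. By (F2), a solution that vanishes at a point also vanishes $r$ steps later. The monodromy over $r$ steps thus preserves the lines of solutions vanishing at $u$, $u+1$ and $u+2$. These are distinct because $W_0W_1\ne0$. So the monodromy is a scalar, and it has determinant one.

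As $u\to\I\infty$ the equation tends, by (F1), to one solved by $\E^{-2\I\gamma mu}$ with $m=\hf(L+\rho+1\pm s)\in\mathbb Z$. Hence the scalar is $1$. By Hilbert's Theorem 90 there are two independent solutions that are rational in $\E^{2\I\gamma u}$. They may be taken even, as the equation is invariant under $u\mapsto-u$. Clearing denominators with a polynomial in $\tau$ shows that $S$ is free of rank two.

Choose a basis $\Q=(P,Q)$ of minimal total degree. The two degrees then differ modulo $r$, so their residues are the two values of $m$. The Wronskian is
\[
\det\big(\Q(u+1),\Q(u)\big)=g(\tau)\,W_0(u+\hf)
\]
with $g$ rational. Since $W_0$ does not vanish on a whole orbit, $g$ is a polynomial. We show that it has no zeroes.

Divide \eqref{bax} by $\sigma_{\rho-1}$ to get
\begin{equation}\label{bax2}
\begin{gathered}
[2u]\,T(u)F(u)=\alpha(u)F(u-1)-\alpha(-u)F(u+1)\,,\\
\alpha(u)=[2u+1]\,[u+\tfrac\rho2\pm\xi_0]\prod_{l=1}^L[u+\hf\pm\xi_l]\,.
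\end{gathered}
\end{equation}
Suppose that $g$ vanishes at $\tau_0=\tau(u_0)$. We find a non-zero constant combination $F$ of $P$ and $Q$ that is divisible by $\tau-\tau_0$. This is impossible for a basis.

If $2u_0\notin\mathbb Z$, then $\alpha(-u)$ has at most one zero per period on the orbit, and we may place it at $u_0$. Choose $F$ with $F(u_0)=F(u_0+1)=0$. By \eqref{bax2}, $F$ vanishes on the whole orbit.

If $u_0=0$ or $u_0=-\hf$, we need double zeroes on the orbit. For $u_0=0$ choose $F(0)=F(1)=0$. Then $F'(0)=0$ by evenness, and \eqref{bax2} to first order at $u=0$ gives $F'(1)=0$. For $u_0=-\hf$ the Wronskian vanishes to third order, so we can choose $F(\hf)=F'(\hf)=0$. By \eqref{special}, $T(\hf)=\alpha(\hf)$. Hence $\alpha(-u)F(u+1)$ vanishes to third order at $u=\hf$, and $F$ has a double zero at $\frac32$.

In both cases $\alpha(-u)\ne0$ for $1\le u\le\frac r2$, so the double zeroes propagate up to $\frac r2$. By evenness and periodicity they fill the orbit.

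Thus $g$ is a constant, which we scale to $1$. This gives \eqref{det} and the sum of the degrees. Finally $\alpha(\xi_0-\frac\rho2)=0$, so \eqref{bax2} determines $\Q(\xi_0-\frac\rho2+i)$, $1\le i\le\rho$, as multiples of $\Q(\xi_0-\frac\rho2)$. The last of these vectors is non-zero, since $W_0(\xi_0+\frac{\rho+1}2)\ne0$.
\end{proof}

\subsection{No crossing}\label{app:cross}

\begin{proof}[Proof of Lemma~\ref{lem:cross}]
Consider the Zariski tangent space of $\Sigma$ at a point over $\mathcal C$. Along a line in $\mathcal C$ the coefficients of the transfer matrix are analytic, Hermitian and commuting. By Rellich's theorem the eigenvalues are analytic along the line. So the tangent space projects \emph{onto} the space $\mathbb C^{L+1}$ of variations $\delta\xi$.

We show that the tangent vectors with $\delta\xi_0=0$ form a space of dimension at most $L$. The projection is then bijective on the tangent space, so $\Sigma$ locally embeds in $\xi$-space. By continuity of eigenvalues the image is a full neighbourhood, which proves the lemma. The count below is the usual one for a Quot scheme on a line.

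Let $X=\mathbb C[y]$, let $X_m$ consist of the polynomials of degree at most $m$, and let $p,q$ be the degrees of $P,Q$. For large $m$,
\[
\dim(S\cap X_m)=\Big\lfloor\frac{m-p}r\Big\rfloor+\Big\lfloor\frac{m-q}r\Big\rfloor+2\,.
\]
By Lemma~\ref{lem:PQ} this is constant on $\Sigma$, even if $p$ and $q$ jump. So the kernels $S\cap X_m$ form holomorphic vector bundles. Differentiating their sections, a tangent vector defines a $\mathbb C[\tau]$-linear map $\delta\colon S\to X/S$ that sends $S\cap X_m$ into the image $\bar X_m$ of $X_m$, for all large $m$.

This map determines the tangent vector. Indeed, if it vanishes then the variation of \eqref{bax} annihilates $P$ and $Q$, so it is a multiple of \eqref{bax}. Then $\delta W_0/W_0$ is $1$-periodic. It has no poles, since $W_0$ does not vanish on a whole orbit, and it tends to zero at $\pm\I\infty$. So $\delta W_0=\delta W_1=0$, whence $\delta\xi=0$ and $\delta T=0$.

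The module $X/S$ is torsion-free, so it is free of rank $r-2$. Fix a large $i$ and put $E_m=\{F\in X/S:\tau^iF\in\bar X_{m+ri}\}$ for $m\ge0$. Then $\delta P\in E_p$ and $\delta Q\in E_q$. The space $\bar X_{m+ri}$ maps onto $(X/S)/\tau^i(X/S)$, which has dimension $(r-2)i$, and the kernel is $\tau^iE_m$. Hence
\[
\dim E_m=m-1-\Big\lfloor\frac{m-p}r\Big\rfloor-\Big\lfloor\frac{m-q}r\Big\rfloor\,.
\]
As $p\not\equiv q \bmod r$, we get $\dim E_p+\dim E_q=p+q-1=L+\rho$.

Let $\operatorname{ev}\colon X\to\mathbb C^{\rho+1}$ be evaluation at the points $\xi_0-\frac\rho2,\dots,\xi_0+\frac\rho2$. The image $\operatorname{ev}S$ is a line at every nearby point of $\Sigma$. Take a non-zero constant combination $F$ of $P,Q$ with $\operatorname{ev}F=0$. Tangent vectors with $\delta\xi_0=0$ must satisfy $\operatorname{ev}\delta F\in\operatorname{ev}S$.

These are $\rho$ linear conditions on $E_p\oplus E_q$. They are independent, because $\delta F$ can be any element of $\bar X_{\deg F}$, and $\deg F\ge\rho+1$. The remaining dimension is at most $L$.
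\end{proof}

\section{Positivity of the pairing}\label{app:pos}

\begin{proof}[Proof of Lemma~\ref{lem:pos}]
The function $8\Re z\ k(u,z)$ is the sum, over the poles $\pm\zeta,\pm\bar\zeta$, of the Green function
\[
\frac12\log\Big(1+\frac{2\cos(\pi\Re u)\cos(\pi\Re\zeta)}{\cosh(\pi\Im(u-\zeta))-\cos(\pi\Re(u-\zeta))}\Big)\,.
\]
As $\Re z=\E^{-\pi\Im\zeta}\cos(\pi\Re\zeta)$, this gives the lower bound and the integral bound in (i). For real $u$ and $|z|<1$,
\begin{equation}\label{series}
k(u,z)=\sum_{m\ \mathrm{odd}}\frac{\Re z^m}{m\Re z}\,\cos m\pi u\,.
\end{equation}
This gives the behaviour as $z\to0$. On the diameter the sum equals $(1+|z|^2)\cos\pi u/\big|1+|z|^2\E^{2\pi\I u}\big|^2$, which completes (i).

The first formula in (ii) follows from \eqref{series} and $\pair\phi b=-2\pi\int_0^{1/2}\log|b(u)|\,\D u/\cos\pi u$. For the inequalities, extend $\log|b|$ and $\log|b'|$ from $[-\hf,\hf]$ antiperiodically to $\mathbb R/2\mathbb Z$. The extensions are $C^1$ away from the zeroes. By the assumption on the zeroes, their convolution is $C^1$ near $\hf$, with derivative $-4\pair b{b'}$ there. Abel summation of its Fourier series gives
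\begin{gather*}
\pair b{b'}=\lim_{x\nearrow1}\frac\pi4\iint\frac{J(xz,w)}{\Re z\,\Re w}\,\D\mu_b(z)\,\D\mu_{b'}(w)\,,\\
J(z,w)=\hf\Re\big(\arctan zw+\arctan z\bar w\big)\,.
\end{gather*}
The function $J$ is bounded and harmonic in each variable on the half-disc. It vanishes when either variable is on the diameter. For $z=\E^{\I\alpha}$ and $w=\E^{\I\beta}$ on the arc it equals
\[
\tfrac\pi8\big(\operatorname{sgn}\cos(\alpha+\beta)+\operatorname{sgn}\cos(\alpha-\beta)\big)\,.
\]
This lies in $[0,\frac\pi4]$, since the two cosines have a non-negative sum. The function $\Re\arctan z$ equals $\frac\pi4$ on the arc and $0$ on the diameter. By the maximum principle,
\[
0\le J(z,w)\le\tfrac4\pi\,\Re\arctan z\ \Re\arctan w\,.
\]
Integrating, and applying the same Abel summation to $\pair b\phi$, proves the claim.
\end{proof}

\section{The empty lattice}\label{app:empty}

Let $L=0$, $r\ge3$ and $0\le\rho\le r-3$. For $\rho=0$ we set $T=[2]$ and omit $\xi_0$. For $\rho\ge1$ the constant function solves \eqref{bax2}: after division by $[2u]$, both sides have degree at most one in $y$, and they agree at $u=\hf$ and to leading order at infinity. In all cases
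\begin{equation}\label{empty}
W_j(u)=\sum_{i=0}^jW_0(u+\tfrac j2-i)\,,
\end{equation}
and \eqref{hirota}, \eqref{half} and Lemma~\ref{lem:T} hold. We show that $\F=\F_r+2\pi^2\epsilon_r(\rho+1)$ at $\xi_0=0$.

\paragraph{The case $\rho=0$.} Here $t_j=[j+1]/N_j$ has no zeroes in the strip. The function $x_j=-\phi\,t_{j-1}t_{j+1}$ runs from $0$ to $[j][j+2]$ along the positive imaginary axis. Integrate $\sum_{(f,g)}\log f(u-\hf)\,\D\log g(u)$, summed over ordered adjacent pairs, around the half-strip $0\le\Re u\le\hf$, $\Im u\ge0$. Choose all logarithms real on the bottom side, which then contributes $-2\F$. The top contributes nothing.

On the vertical sides we have $|t_j(\pm\hf+\I t)|^2=1+x_j(\I t)$ and $|\phi(\pm\hf+\I t)|=1$. The argument of $t_j(\hf+\I t)$ vanishes at $t=0$ and $t=\infty$. The real part of Cauchy's theorem therefore reads
\begin{align*}
2\F&=\frac12\sum_j\int\big(\log x_j\ \D\log(1+x_j)-\log(1+x_j)\ \D\log x_j\big)\\
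&=-\sum_{m=2}^{r-2}\mathrm L\big(1-[m]^{-2}\big)\,,
\end{align*}
where $\mathrm L$ is the Rogers dilogarithm. The identities \cite{Kir}
\[
\mathrm L(x)+\mathrm L(1-x)=\frac{\pi^2}6\,,\qquad\sum_{m=2}^{r-2}\mathrm L\big([m]^{-2}\big)=\frac{\pi^2}3\,\frac{r-3}r
\]
give $\F=\F_r$.

\paragraph{The case $\rho\ge1$.} As $\xi_0\to\I\infty$, the $t_j$ and $\Phi_j$ tend to those for $\rho=0$, by \eqref{empty}. Lemma~\ref{lem:cons} thus gives $\F=\F_r-\pi\,\theta_0(\I\infty)$ at $\xi_0=0$. For $j=\rho$ and $u=\xi_0-\hf$ only the last term of \eqref{empty} survives, and
\[
T_\rho(\xi_0-\hf)=\prod_{i=1}^\rho[i]\,[i+1-2\xi_0]\,.
\]
Its argument changes by $\hf\gamma\rho(\rho+3)-\hf\pi\rho$ as $\xi_0$ goes from $0$ to $\I\infty$. The function $N_\rho(\xi_0-\hf)$ contains $\rho$ outer factors of $[m\pm u]$ evaluated at $2\xi_0-\hf$. Each changes its argument by $\gamma/2$, and the other factors have no net change. Hence
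\[
\theta_0(\I\infty)=\hf\gamma\rho(\rho+2)-\hf\pi\rho=-2\pi\,\epsilon_r(\rho+1)\,,
\]
as required.

\end{document}
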